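# Banach space representations and the dimension of Hecke algebras

Claude

*Autonomous unpublished manuscript*

Let $G$ be a connected semisimple group over $\mathbb Q$. Let $b$ be the dimension of a Borel subgroup of $G_{\bar{\mathbb Q}}$, and let $l_0$ be the absolute rank of $G$ minus the rank of a maximal compact subgroup of $G(\mathbb R)$. The completed cohomology of $G$ is an admissible Banach space representation in the sense of Schneider and Teitelbaum [ST1], and the Hecke operators away from $p$ act on it. The deformation theory of Galois representations suggests that the resulting Hecke algebra is noetherian of dimension $1+b-l_0$ ([CE2], [Eme3]). The known results on this conjecture concern groups for which Galois representations are available or are assumed to exist; see [GM], [Böc], [Che], [GN] and the recent preprint [OAI].

We prove an upper bound which contains the term $l_0$ and holds for every $G$ and every $p$. Since the Hecke algebra is not known to be noetherian, we measure its size by a Hilbert function. Fix a level, and let $I_c$ be the ideal of Hecke operators whose eigenvalues on all cohomological cusp forms of this level, of all weights, are divisible by $p^c$. We show (Thm. 4.1) that the Hecke algebra modulo $I_c$ is additively generated by $O(c^e)$ elements, and hence has length $O(c^{1+e})$, where
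$$
e=b\quad\text{if } l_0=0,\qquad\qquad e=b-l_0-1\quad\text{if } l_0>0 .
$$
So whenever $G(\mathbb R)$ has no discrete series, the cusp forms of a fixed level fill a space of strictly smaller dimension than the conjectured one. This is a general form of the scarcity of classical points studied in [CM] and [APS].

We also show (Thm. 4.3) that the set of all eigensystems in completed cohomology, classical or not, has Hausdorff dimension at most $b-\min(l_0,1)$. This is the conjectured value when $l_0\le 1$, which includes the semisimple groups with discrete series, arithmetic hyperbolic manifolds, and $SL_3$ and $SL_4$ over $\mathbb Q$.

These results do not settle the conjecture. We prove neither noetherianity nor any lower bound, and our bound on the Krull dimension itself (Cor. 4.4) is conditional. For $l_0\ge 2$ the full saving $l_0$ is obtained only for cusp forms of fixed level.

The proof uses the duality of [ST1] to pass to a finitely generated Iwasawa module. We localize this module on the flag variety and then count, in the manner of Burchnall and Chaundy [BC]. Localization of Iwasawa modules and Bernstein's inequality for Tate–Weyl algebras are due to Ardakov and Wadsley [AW1]. We need versions with a variable central character and without restriction on $p$, and we include proofs. The additional saving of $1$ combines a theorem of Calegari and Emerton [CE1] with a faithfulness statement of the kind found in [AW2]. Fu [Fu] used this combination to bound the dimensions of spaces of Bianchi forms.

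The coefficient field is a finite extension $K$ of $\mathbb Q_p$. We write $o$ for its valuation ring, $\pi$ for a uniformizer, $k$ for the residue field and $q$ for the cardinality of $k$, and we normalize $|\pi|=q^{-1}$. Modules are left modules unless stated otherwise. Except for one Čech complex, all complexes are homological and vanish in negative degrees.

## 1. Eigensystems

Let $T$ be any commutative $o$-algebra. An *eigensystem* is an $o$-algebra homomorphism $\lambda$ from $T$ to the valuation ring of a finite extension of $K$. Its kernel $\mathfrak m_\lambda$ in $T\otimes_o K$ is a maximal ideal, with residue field $K_\lambda$. If $T$ acts on a $K$-vector space $N$ we put
$$
\operatorname{Sp}(N):=\{\lambda:\ \mathfrak m_\lambda N\neq N\}.
$$
For finite dimensional $N$ this is the usual set of systems of eigenvalues.

**Definition:** *For a set $\Sigma$ of eigensystems and $c\ge1$ let*
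$$
I_c(\Sigma):=\{t\in T:\ |\lambda(t)|\le|\pi|^c\ \text{ for all }\lambda\in\Sigma\},\qquad h_\Sigma(c):=\dim_k T/(I_c(\Sigma)+\pi T).
$$

Thus $h_\Sigma(c)$ is the minimal number of generators of the $o$-module $T/I_c(\Sigma)$. This module is killed by $\pi^c$, so its length is at most $c\,h_\Sigma(c)$. A submodule of an $o$-module with $n$ generators again has $n$ generators. In particular $h_{\Sigma\cup\Sigma'}\le h_\Sigma+h_{\Sigma'}$.

If $u=(u_1,\dots,u_a)$ are commuting endomorphisms of a complex $C$, we write $\operatorname{Kos}(u;C)$ for the total Koszul complex.

**Lemma 1.1:** *Let $C$ be a complex of modules over a ring $R$, with noetherian homology modules. Then $\operatorname{Kos}(u;C)$ is acyclic if and only if $\sum_j u_jH_i(C)=H_i(C)$ for all $i$.*

Proof: First let $N$ be a single noetherian module with commuting endomorphisms $u_j$. Let $I$ be the ideal which they generate in $\mathbb Z[u]$, and suppose that $IN=N$. The module $\bigoplus_n I^nN$ is a quotient of $N[X_1,\dots,X_a]$, so it is noetherian over $R[X_1,\dots,X_a]$. Hence every $u$-stable submodule $N_0\subseteq N$ satisfies $N_0=N_0\cap I^nN\subseteq IN_0$ for large $n$. The same holds for finite sums of copies of $N$, and so for the cycles in $\operatorname{Kos}(u;N)$. As $I$ kills Koszul homology, $\operatorname{Kos}(u;N)$ is acyclic.

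Now use the spectral sequence $H_j(\operatorname{Kos}(u;H_i(C)))\Rightarrow H_{i+j}(\operatorname{Kos}(u;C))$. If the condition holds for all $i$, then all its terms vanish. Otherwise take the smallest $i$ for which it fails. The rows below the $i$-th vanish, so the nonzero term $H_i(C)/IH_i(C)$ survives.

The function $h_\Sigma$ controls the number of rational points of $\Sigma$.

**Lemma 1.2:** *If $h_\Sigma(c)=O(c^e)$, then the $o$-valued members of $\Sigma$ fall into $O((nq^n)^e)$ congruence classes modulo $\pi^n$.*

Proof: Let $\lambda_1,\dots,\lambda_\nu\in\Sigma$, with $\nu\geq 2$, be $o$-valued and pairwise incongruent modulo $\pi^n$. For each pair, the $t\in T$ on which the two are congruent form a proper subgroup of finite index. By averaging, some $t$ separates at least half of any given set of pairs. So there are $t_1,\dots,t_a$, with $a\le 2\log_2\nu+1$, which together separate all pairs modulo $\pi^n$.

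The polynomial $\delta(x)=(x^q-x)/\pi$ maps $o$ to $o$, and $|\delta(x)-\delta(x')|=|x-x'|/|\pi|$ if $|x-x'|<1$. Hence the residues modulo $\pi$ of the iterates $\delta^j(x)$, $0\le j<n$, determine $x$ modulo $\pi^n$. Put
$$
f_i:=\prod_{l=1}^a\ \prod_{j=0}^{n-1}\Big(1-\big(\delta^j(t_l)-\delta^j(\lambda_i(t_l))\big)^{q-1}\Big).
$$
Then $\lambda_i(f_i)=1$, and $\lambda_{i'}(f_i)\in\pi o$ for $i'\ne i$. The denominator of $\delta^j$ divides $\pi^{(q^j-1)/(q-1)}$, so $\pi^{aq^n}f_i$ is a polynomial in the $t_l$ with coefficients in $o$.

Let $c=aq^n+1$. An $o$-linear combination of the $\pi^{aq^n}f_i$ can lie in $I_c(\Sigma)$ only if all its coefficients lie in $\pi o$. Therefore $\nu\le h_\Sigma(c)=O((q^n\log\nu)^e)$. This gives $\log\nu=O(n)$, and then the assertion.

## 2. Commuting operators over Tate–Weyl algebras

Fix integers $d\ge1$ and $s\ge0$ and an element $0\ne\hbar\in\pi o$. Let $W^\circ$ be the $\pi$-adic completion of the $o$-algebra with generators $y_1,\dots,y_{2d+s}$ and relations $[y_{d+i},y_i]=\hbar$ for $1\le i\le d$, all other pairs of generators commuting. We call $W:=W^\circ\otimes_oK$ a *Tate–Weyl algebra of type $(d,s)$*. The ordered monomials $y^\alpha$ form an orthonormal basis, and $W^\circ/\pi W^\circ=k[y]$. So $W^\circ$ and $W$ are noetherian domains.

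The elements $\pi y_i$ generate a subalgebra whose $\pi$-adic completion we denote by $W'^\circ\subseteq W^\circ$. Then $W':=W'^\circ\otimes_o K$ is again a Tate–Weyl algebra of type $(d,s)$.

A *lattice* in a finitely generated $W$-module is a finitely generated $W^\circ$-submodule which spans it over $K$. Lattices are $\pi$-adically complete. An action of $T$ by module endomorphisms is called *bounded* if it preserves a lattice. We use the same terms for modules over Iwasawa algebras.

The proof of the next lemma follows an argument of Berthelot [Ber].

**Lemma 2.1:** *$W$ is flat over $W'$.*

Proof: The ring $R:=W'\cap W^\circ$ is the union of the subgroups $F_n=\sum_{|\alpha|\le n}W'^\circ y^\alpha$. Since $[y_i,W'^\circ]\subseteq W'^\circ$, these form a ring filtration, whose graded ring is generated over $W'^\circ$ by finitely many central elements. So $R$ is noetherian. Its $\pi$-adic completion is $W^\circ$, which is therefore flat over $R$. Now invert $\pi$.

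For $s=0$ the following is Bernstein's inequality ([AW1] Thm. B).

**Lemma 2.2:** *If $N^\circ$ is a lattice in a nonzero finitely generated $W$-module $N$, then the support of the $k[y]$-module $N^\circ/\pi N^\circ$ has dimension at least $d$.*

Proof: Suppose not. Give $N^\circ/\pi N^\circ$ a good filtration with respect to the degree. The support of the graded module is a cone $C\subseteq\mathbb A^{2d+s}$ of dimension at most $d-1$.

The smooth connected group $\mathcal G=(Sp_{2d}\times GL_s)\ltimes\mathbb G_a^{2ds}$ acts by the linear substitutions of the $y_i$ which preserve the relations. Over $\bar k$ its orbits on $\mathbb P^{2d+s-1}$ are the subspace $y_{2d+1}=\dots=y_{2d+s}=0$ and, if $s>0$, its complement. The subspace $L$ given by $y_1=\dots=y_{d-1}=0$ meets each orbit in codimension $d-1$, whereas $\dim\mathbb P(C)\le d-2$. Counting dimensions, we see that a general translate of $L$ misses $\mathbb P(C)$. After a finite unramified extension of $K$ and a substitution from $\mathcal G(o)$ we may assume that $L$ itself does.

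Then $N^\circ/\pi N^\circ$ is finitely generated over $k[y_1,\dots,y_{d-1}]$. Hence $N$ is finitely generated over the commutative Tate algebra $K\langle y_1,\dots,y_{d-1}\rangle$. For a suitable maximal ideal $\mathfrak n$ of this algebra, $N/\mathfrak nN$ is nonzero and finite dimensional over $K$. Both $y_d$ and $y_{2d}$ act on it, with commutator $\hbar\neq 0$. Taking traces gives a contradiction.

We come to the basic estimate.

**Proposition 2.3:** *Let $N'$ be a finitely generated $W'$-module with a bounded action of $T$. Put $\varepsilon=1$ if $N'$ is a torsion module and $\varepsilon=0$ otherwise. Then $\Sigma:=\operatorname{Sp}(W\otimes_{W'}N')$ satisfies*
$$
h_\Sigma(c)=O(c^{\,d+s-\varepsilon}).
$$

Proof: Let $N'^\circ$ be a $T$-stable lattice with generators $v_1,\dots,v_a$. Let $N^\circ$ be the lattice which they generate in $N:=W\otimes_{W'}N'$, and put $n:=2d+s-\varepsilon$.

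We first bound the image of $N'^\circ$ in $N^\circ/\pi^jN^\circ$. The support of $N'^\circ/\pi N'^\circ$ has dimension at most $n$, because in the torsion case each $v_i$ is killed by an element of $W'^\circ\setminus\pi W'^\circ$. So there are a constant $C$ and a $k$-basis of $N'^\circ/\pi N'^\circ$ consisting of elements $(\pi y)^\alpha v_i$, such that for every $j\ge1$ at most $Cj^n$ of them have $|\alpha|<j$. These elements generate $N'^\circ/\pi^jN'^\circ$, and those with $|\alpha|\ge j$ map into $\pi^jN^\circ$. Hence
$$
\text{the image of }N'^\circ\text{ in }N^\circ/\pi^jN^\circ\text{ is generated over $o$ by at most }Cj^n\text{ elements.}\tag{$*$}
$$

Next let $\lambda\in\Sigma$. The nonzero module $Q_\lambda:=N/\mathfrak m_\lambda N$ is finitely generated over the Tate–Weyl algebra $W\otimes_KK_\lambda$. Let $Q_\lambda^\circ$ be the lattice over this algebra generated by the $v_i$. By Lemma 2.2, some $v=v_i$ generates a submodule of dimension at least $d$ in the reduction of $Q^\circ_\lambda$. So there is a set $J$ of $d$ variables which are algebraically independent modulo the annihilator of this submodule. This means that the vectors $y^\beta v$, $\beta\in\mathbb N_0^J$, are orthonormal for the norm defined by $Q_\lambda^\circ$. There are only finitely many pairs $(v,J)$. By subadditivity of $h$ we may replace $\Sigma$ by a subset on which one pair works for all $\lambda$.

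Let $t_1,\dots,t_\nu\in T$ be linearly independent in $T/(I_c(\Sigma)+\pi T)$. For $1\le l\le\nu$ and $\beta\in\{0,\dots,c-1\}^J$ we have
$$
\pi^{dc}y^\beta t_lv=\pi^{dc-|\beta|}(\pi y)^\beta t_lv\in N'^\circ .
$$
These are $\nu c^d$ elements. Suppose that $\nu c^d>C((d+1)c)^n$. By $(*)$ there are $a_{l\beta}\in o$, not all in $\pi o$, such that the elements $u_\beta:=\sum_la_{l\beta}t_l$ satisfy
$$
\pi^{dc}\sum_\beta y^\beta u_\beta v\in\pi^{(d+1)c}N^\circ .
$$
In $Q_\lambda$ this reads $\sum_\beta\lambda(u_\beta)y^\beta v\in\pi^cQ^\circ_\lambda$. By orthonormality $|\lambda(u_\beta)|\le|\pi|^c$ for all $\lambda\in\Sigma$ and all $\beta$. So every $u_\beta$ lies in $I_c(\Sigma)$, contrary to the choice of the $t_l$. Therefore $\nu\le C(d+1)^nc^{n-d}$.

## 3. Iwasawa modules and the flag variety

Let $H_0$ be a compact $p$-adic Lie group whose Lie algebra $\mathfrak g\neq0$ is semisimple and splits over $K$. Let $r$ be the rank of $\mathfrak g_K$ and $d$ the number of positive roots.

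For a uniform open subgroup $H\subseteq H_0$ the ring $K[[H]]=K\otimes_o o[[H]]$ is a noetherian domain of finite global dimension ([Laz], [Ven]). We call a finitely generated $K[[H_0]]$-module *torsion* if it is torsion over one, and hence over every, such $K[[H]]$.

Let $R$ be a $K$-Banach algebra with unit ball $R^\circ$, and let $\rho:\mathfrak g\to R$ be a Lie homomorphism. If $\rho(\log H)\subseteq p^2R^\circ$, then $g\mapsto\exp\rho(\log g)$ is a continuous homomorphism on $H$, by the Campbell–Hausdorff formula. By [ST1] Lemma 2.1 it extends to a continuous ring homomorphism $o[[H]]\to R^\circ$. We apply this to the following algebras.

Let $\mathbf G$ be the simply connected Chevalley group over $o$ attached to $\mathfrak g_K$, with Lie algebra $\mathfrak g_o\subseteq\mathfrak g_K$. Fix $m\ge1$, put $U_m:=U(p^m\mathfrak g_o)$, and let
$$
A=A_m:=\widehat{U_m}\otimes_oK .
$$
Let $X=\mathbf G/\mathbf B$ be the flag scheme. The base affine space $\mathbf G/\mathbf N\to X$ is a torsor under the Cartan torus, whose Lie algebra over $K$ we call $\mathfrak h$. Let $\widetilde{\mathcal T}$ be the sheaf on $X$ of torus invariant vector fields on this torsor. Let $\mathcal D$ be the sheaf of rings of differential operators on it generated by $\mathcal O_X$ and $p^m\widetilde{\mathcal T}$ (see [AW1] §§4–6). There is a filtered ring homomorphism $U_m\to\mathcal D(X)$, and $\operatorname{gr}\mathcal D\cong\operatorname{Sym}\widetilde{\mathcal T}$.

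The symmetric algebra $S(\mathfrak h)$ is central in $\mathcal D_K$, and the centre $Z$ of $U(\mathfrak g_K)$ maps into it by the Harish-Chandra homomorphism. We use the classical facts ([BB], [Mil] §3) that
$$
H^0(X_K,\mathcal D_K)=U(\mathfrak g_K)\otimes_ZS(\mathfrak h),\qquad H^i(X_K,\mathcal D_K)=0\quad\text{for } i>0,
$$
and that $S(\mathfrak h)$ is free of finite rank over $Z$.

The translates $X_w\cong\mathbb A^d_o$ of the big cell by the elements $w$ of the Weyl group cover $X$, and the torsor is trivial over each of them. Let $x_1,\dots,x_d$ be coordinates on $X_w$, and let $\tau_1,\dots,\tau_r\in\mathfrak h$ be a basis of the cocharacter lattice. Then $\mathcal D(X_w)$ is generated by the $x_i$, the $p^m\partial/\partial x_i$ and the $p^m\tau_j$. So
$$
W_w:=\widehat{\mathcal D(X_w)}\otimes_oK
$$
is a Tate–Weyl algebra of type $(d,r)$, and it receives a homomorphism from $A$.

**Proposition 3.1:** *Let $C$ be a complex of free $A$-modules. If $W_w\otimes_AC$ is acyclic for every $w$, then $C$ is acyclic.*

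Proof: Let $\mathcal K$ be the alternating Čech complex of $\mathcal D$ for the covering $(X_w)$. It is a bounded complex of filtered right $U_m$-modules. Since $\mathfrak g_o\otimes\mathcal O_X\to\widetilde{\mathcal T}$ is surjective and $X$ is proper, the cohomology of $\operatorname{Sym}\widetilde{\mathcal T}$ is finitely generated over $\operatorname{Sym}\mathfrak g_o$. So the cohomology of $\mathcal K$ is finitely generated over $U_m$.

A suitably scaled $Z$-basis of $S(\mathfrak h)$ gives a map $U_m^{\,n}\to\mathcal K$, with $n\geq 1$, which is a quasi-isomorphism after inverting $\pi$. Its cone is a complex of torsionfree $o$-modules whose cohomology is killed by a power of $\pi$. The same then holds for the $\pi$-adic completion of the cone. Hence $A^n\to\widehat{\mathcal K}_K$ is a quasi-isomorphism of complexes of right $A$-modules, and $C^n$ is quasi-isomorphic to the total complex $\widehat{\mathcal K}_K\otimes_AC$.

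Each term of $\widehat{\mathcal K}_K$ is a finite sum of rings $R$ for which $A\to R$ factors through some $W_w$. The acyclic complex of free modules $W_w\otimes_AC$ is contractible, so $R\otimes_AC$ is acyclic. It follows that $\widehat{\mathcal K}_K\otimes_AC$ is acyclic.

By a *flat* of dimension $s$ we mean an affine subspace $\Psi\subseteq\mathfrak h^*$ of dimension $s$ which contains an integral weight $\kappa$ and whose direction is defined over $\mathbb Q$. For a suitable basis $\tau_j$ it is given by the equations $\tau_j-\kappa(\tau_j)=0$ for $j>s$. These equations form a central regular sequence in $W_w$ and in $W'_w$. The quotients $W_{w,\Psi}$ and $W'_{w,\Psi}$ are a pair of algebras $W\supseteq W'$ of type $(d,s)$ as in section 2.

The image of $\mathfrak g$ in $W_w$ consists of polynomials in the generators, so it lies in $W'_w$. We call a uniform open subgroup $H$ *small* (for $m$) if $\log H$ maps into $p^2\widehat{U_m}$ and into every $p^2W_w'^\circ$. For small $H$ we obtain compatible homomorphisms from $K[[H]]$ to $A$, $W'_{w,\Psi}$ and $W_{w,\Psi}$.

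**Lemma 3.2:** *For small $H$ the map $K[[H]]\to W'_{w,\Psi}$ is injective.*

Proof: By passing to a further quotient we may assume that $\Psi$ is a point. Then $W_{w,\Psi}$ acts on $R=K\langle x_1,\dots,x_d\rangle$. For $g\in H$ the element $\log g$ acts as $D_g+f_g$, with a derivation $D_g$ and a function $f_g$, both of norm at most $|p|^2$. By the Leibniz rule $g$ acts as
$$
\varphi\longmapsto j_g\cdot\sigma_g(\varphi),
$$
where $\sigma_g=\exp D_g$ is a ring automorphism and $j_g=\exp(D_g+f_g)(1)$ is a unit.

Since $\mathfrak g$ acts faithfully on the flag variety and $D_g=\log\sigma_g$, the continuous map $g\mapsto\sigma_g(x)\in R^d$ is injective. Let $F$ be the completed fraction field of $R$. By Kaplansky's Stone–Weierstrass theorem [Kap], the functions $g\mapsto\varphi(\sigma_g(x))$ with $\varphi\in K[x]$ span a dense $F$-subspace of $C(H,F)$. So do their products with $j_g$. A measure $\mu\in K[[H]]$ in the kernel satisfies $\int_H j_g\,\varphi(\sigma_g(x))\,d\mu(g)=0$ for all $\varphi$, and therefore vanishes.

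**Lemma 3.3:** *For each $m$ let $H_m$ be small for $m$, and suppose that the $H_m$ shrink to $\{1\}$. If $Q$ is a nonzero finitely generated $K[[H_0]]$-module, then $A_m\otimes_{K[[H_m]]}Q\ne0$ for all large $m$.*

Proof: By [ST1] Thm. 3.5, $Q$ is the continuous dual of a nonzero admissible Banach space representation $E$. The locally analytic vectors are dense in $E$ ([ST2] Thm. 7.1). Let $v\neq0$ be one of them. Expanding its orbit map in a power series, we find a Lie lattice $L\subseteq\mathfrak g$ such that $U(L)v$ is bounded and $\exp(Y)v'=\sum_nY^nv'/n!$ for all $Y\in L$ and $v'\in U(\mathfrak g)v$.

Take $m$ so large that $p^m\mathfrak g_o\subseteq o\otimes L$ and $\log H_m\subseteq L$. Let $a\mapsto\check a$ be the antipode of $U(\mathfrak g_K)$. Then $a\mapsto\check av$ extends to a continuous map $\iota:A_m\to E$ with $\iota(ag)=g^{-1}\iota(a)$ for $g\in H_m$. By continuity, $a\otimes\ell\mapsto\ell(\iota(a))$ is a well defined linear form on $A_m\otimes_{K[[H_m]]}Q$. It is nonzero because $\iota(1)=v$.

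Every finite dimensional $\mathfrak g_K$-module $V$ contains a $\mathfrak g_o$-stable lattice. By means of the antipode we view $V$ as a right $A$-module, and hence as a right $K[[H]]$-module for small $H$.

**Theorem 3.4:** *Let $M$ be a finitely generated $K[[H_0]]$-module with a bounded action of $T$. Put $\varepsilon=1$ if $M$ is torsion and $\varepsilon=0$ otherwise.*

*i. Let $H$ be small for some $m$, and let $\Xi\subseteq\mathfrak h^*$ be a linear subspace of dimension $s$ defined over $\mathbb Q$. Let $\Sigma$ be the union of the sets $\operatorname{Sp}\big(\operatorname{Tor}_i^{K[[H]]}(V,M)\big)$, for all $i$ and all finite dimensional simple $\mathfrak g_K$-modules $V$ with highest weight in $\Xi$. Then $h_\Sigma(c)=O(c^{\,d+s-\varepsilon})$.*

*ii. The set $\operatorname{Sp}(M)$ is a countable union of sets $\Sigma$ with $h_\Sigma(c)=O(c^{\,d+r-\varepsilon})$.*

Proof: Fix $m$ and a small $H$, and put $\Lambda:=K[[H]]$. Let $P$ be the bar resolution of $M$ over the $K$-algebra $\Lambda$. It is a free resolution on which $T$ acts. For a flat $\Psi$ consider
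$$
N'_{w,\Psi,i}:=H_i(W'_{w,\Psi}\otimes_\Lambda P)=\operatorname{Tor}_i^\Lambda(W'_{w,\Psi},M).
$$
These modules are finitely generated, and they vanish for large $i$. The action of $T$ on them is bounded: if $M^\circ\subseteq M$ is a $T$-stable lattice, then the image of $\operatorname{Tor}_i^{o[[H]]}(W'^\circ_{w,\Psi},M^\circ)$ is one too. By Lemma 3.2 the skew field of fractions of $W'_{w,\Psi}$ contains that of $\Lambda$. So if $M$ is torsion, then all $N'_{w,\Psi,i}$ are torsion.

By Lemma 2.1 the base change of $N'_{w,\Psi,i}$ to $W_{w,\Psi}$ is $H_i(W_{w,\Psi}\otimes_\Lambda P)$. Prop. 2.3 now shows that the set
$$
\Sigma(\Psi):=\bigcup_{w,i}\operatorname{Sp}\big(H_i(W_{w,\Psi}\otimes_\Lambda P)\big)
$$
satisfies $h_{\Sigma(\Psi)}(c)=O(c^{\,d+\dim\Psi-\varepsilon})$.

Let $\mathcal F$ be a finite set of flats, and let $\lambda$ be an eigensystem which lies in no $\Sigma(\Psi)$ with $\Psi\in\mathcal F$. Only finitely many nonzero modules are involved, and they are noetherian. So there is a finite family $t$ in $\mathfrak m_\lambda$ with $\sum_jt_jN=N$ for each of these modules $N$. Put $C:=\operatorname{Kos}(t;A\otimes_\Lambda P)$, a complex of free $A$-modules. By Lemma 1.1,
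$$
W_{w,\Psi}\otimes_AC\ \text{ is acyclic for all $w$ and all }\Psi\in\mathcal F.\tag{$**$}
$$

ii. Take $\mathcal F=\{\mathfrak h^*\}$. If $\lambda\notin\Sigma(\mathfrak h^*)$, then $C$ is acyclic by $(**)$ and Prop. 3.1. In particular $A\otimes_\Lambda(M/\mathfrak m_\lambda M)=0$, since this is a quotient of $H_0(C)$. By Lemma 3.3, $\operatorname{Sp}(M)$ is therefore contained in the union of the sets $\Sigma(\mathfrak h^*)$ formed for the pairs $(m,H_m)$.

i. Let $V$ have highest weight in $\Xi$, and let $z$ be a finite family generating the maximal ideal of $Z$ which kills the right module $V$. By Harish-Chandra's theorem, the points of $\mathfrak h^*$ above this ideal are obtained from the highest weight by a fixed finite set of affine automorphisms of the weight lattice. So they lie on the members of a finite set $\mathcal F$ of flats of dimension $s$, which depends only on $\Xi$. It suffices to show that $\Sigma\subseteq\bigcup_{\Psi\in\mathcal F}\Sigma(\Psi)$.

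Suppose that $\lambda$ occurs in some $\operatorname{Tor}_i^\Lambda(V,M)$ but not in this union, and choose $t$ and $C$ as above. By Lemma 1.1 the complex $V\otimes_AC=\operatorname{Kos}(t;V\otimes_\Lambda P)$ is not acyclic. The family $z$ is central in $A$ and kills $V$. So $V\otimes_A\operatorname{Kos}(z;C)$ is a direct sum of shifts of $V\otimes_AC$. Hence the complex of free modules $\operatorname{Kos}(z;C)$ is not acyclic. By Prop. 3.1 the same is true of $\operatorname{Kos}(z;W_w\otimes_AC)$ for some $w$.

By Lemma 1.1, some homology module $N$ of $W_w\otimes_AC$ then satisfies $\sum_jz_jN\ne N$. The ideal which $z$ generates in $S(\mathfrak h)$ contains a product of powers of the maximal ideals $\mathfrak n_\kappa$ of the points $\kappa$ above it. So $\mathfrak n_\kappa N\neq N$ for one such $\kappa$. Choose $\Psi\in\mathcal F$ through $\kappa$. Its equations $u$ lie in $\mathfrak n_\kappa$, so $\operatorname{Kos}(u;W_w\otimes_AC)$ is not acyclic, again by Lemma 1.1. As $u$ is a regular sequence, this complex is quasi-isomorphic to $W_{w,\Psi}\otimes_AC$. This contradicts $(**)$.

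## 4. Hecke algebras

Let $G\ne1$ be a connected semisimple group over $\mathbb Q$, and take $K$ large enough to split $G$. Groups over other number fields are included by restriction of scalars. With $d$ and $r$ as in section 3 we have $b=d+r$. For a maximal compact subgroup $K_\infty\subseteq G(\mathbb R)$ we have $l_0=r-\operatorname{rank}K_\infty$.

Fix a compact open subgroup $U=U^pU_p\subseteq G(\mathbb A_f)$, and a finite set of primes $S\ni p$ outside of which $U$ is a product of hyperspecial subgroups. From now on
$$
T:=\bigotimes_{\ell\notin S}o[U_\ell\backslash G(\mathbb Q_\ell)/U_\ell],\qquad Y(U):=G(\mathbb Q)\backslash G(\mathbb A)/K_\infty^\circ U .
$$
An irreducible algebraic representation $V$ of $G_K$ defines a local system on $Y(U)$ through the action of $U_p$, and $T$ acts on $H^*(Y(U),V)$ with integral eigenvalues. Fix an isomorphism $\bar K\cong\mathbb C$. Let $\Sigma_{\rm cusp}(U)$ be the set of eigensystems which occur in the cuspidal part of $H^*(Y(U),V)$ for some $V$. They are not required to be defined over $K$.

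Let $M_j$ be the completed homology of tame level $U^p$ in degree $j$, tensored with $K$, and put $M:=\bigoplus_jM_j$. We use three known facts.

(a) The module $M$ is finitely generated over $K[[U_p]]$, the action of $T$ on it is bounded, and $M_j$ is dual to the completed cohomology $\widetilde H^j(U^p)_K$. For sufficiently small open $H\subseteq U_p$ there is a $T$-equivariant spectral sequence
$$
\operatorname{Tor}_i^{K[[H]]}(V,M_j)\Longrightarrow H_{i+j}(Y(U^pH),V)
$$
([Eme1] §2, [CE2]).

(b) If $l_0>0$, that is, if $G(\mathbb R)$ has no discrete series, then $M$ is torsion ([CE1] §3, [CE2]).

(c) Choose a fundamental Cartan subalgebra and a positive system which are stable under the Cartan involution $\theta$. If $V$ tensored with some irreducible unitary representation has nonzero relative Lie algebra cohomology, then the highest weight of $V$ is fixed by $\theta$ ([BW] II.6.12).

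The fixed space $\Xi$ of $\theta$ in (c) is defined over $\mathbb Q$ and has dimension $\operatorname{rank}K_\infty=r-l_0$. If it contains the highest weight of $V$, then it also contains that of $V^*$.

**Theorem 4.1:** *Put $e=b$ if $l_0=0$ and $e=b-l_0-1$ if $l_0>0$. Then the $o$-module $T/I_c(\Sigma_{\rm cusp}(U))$ is generated by $O(c^e)$ elements and has length $O(c^{1+e})$.*

Proof: Choose $H\subseteq U_p$ as in (a) and small for $m=1$. Shrinking $H$, we may assume that every $g\in H$ acts as $\exp(\log g)$ in one faithful algebraic representation. This property passes to tensor products, duals and subrepresentations. So for every $V$ the algebraic action of $H$ is the one used in section 3.

Let $\lambda\in\Sigma_{\rm cusp}(U)$ occur with coefficients $V$. By (c) the highest weight of $V^*$ lies in $\Xi$. Pullback to $Y(U^pH)$ is injective on cohomology, so $\lambda$ occurs in the dual space $H_*(Y(U^pH),V^*)$. By (a) it occurs in one of the finite dimensional spaces $\operatorname{Tor}_i^{K[[H]]}(V^*,M)$. Now apply Thm. 3.4.i with $s=r-l_0$, using (b) if $l_0>0$.

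In concrete terms, there is a constant $C$ with the following property. Among any $\nu>Cc^e$ Hecke operators there is a linear combination, with at least one unit coefficient, whose eigenvalue on every cohomological cusp form of level $U$ is divisible by $\pi^c$.

**Corollary 4.2:** *The $o$-valued members of $\Sigma_{\rm cusp}(U)$ fall into $O((nq^n)^e)$ classes modulo $\pi^n$. If $a>e$ and $t_1,\dots,t_a\in T$, then the closure of the set of their eigenvalues $(\lambda(t_1),\dots,\lambda(t_a))$ has measure zero in $o^a$.*

Proof: The first assertion follows from Thm. 4.1 and Lemma 1.2. The closure therefore meets only $O((nq^n)^e)$ of the $q^{na}$ residue classes modulo $\pi^n$.

For $l_0>0$ we may take $a=b-l_0$. So in a $K$-analytic family of eigensystems of the conjectured dimension, with Hecke eigenvalues as local coordinates, the cuspidal points of level $U$ are nowhere dense.

We turn to arbitrary eigenvectors in completed cohomology. Let $\mathcal X(K)$ be the set of $o$-valued eigensystems which have a nonzero eigenvector in some $\widetilde H^j(U^p)_K$. We give it the metric $\sup_{t\in T}|\lambda(t)-\lambda'(t)|$. With our normalization $o$ has Hausdorff dimension $1$.

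**Theorem 4.3:** *The Hausdorff dimension of $\mathcal X(K)$ is at most $b-\min(l_0,1)$. In particular, if $a>b-\min(l_0,1)$, then any $a$ Hecke operators map $\mathcal X(K)$ onto a set of measure zero in $o^a$.*

Proof: By the duality in (a) we have $\mathcal X(K)\subseteq\operatorname{Sp}(M)$. Put $e'=b-\min(l_0,1)$. By (b), Thm. 3.4.ii and Lemma 1.2, $\mathcal X(K)$ is a countable union of sets each of which is covered by $O((nq^n)^{e'})$ balls of radius $q^{-n}$. Both assertions follow.

**Corollary 4.4:** *Let $R$ be a complete noetherian local domain with finite residue field which is a flat $o$-algebra, and let $T\to R$ be a homomorphism with dense image. Suppose that all $\bar K$-points of $R[1/p]$ outside a proper Zariski closed subset have an eigenvector in completed cohomology. Then*
$$
\dim R\le 1+b-\min(l_0,1).
$$

Proof: Put $a=\dim R-1$. After enlarging $K$ we find a $K$-rational regular point of $R[1/p]$ outside the exceptional set. Near it the $K$-points form a $K$-analytic manifold of dimension $a$, and they belong to $\mathcal X(K)$. Since $T$ has dense image, the differentials of its elements span the cotangent space. So some $t_1,\dots,t_a\in T$ are local coordinates, and they map $\mathcal X(K)$ onto a subset of $o^a$ with nonempty interior. Now apply Thm. 4.3.

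We end with three examples.

- For $PGL_2$ over $\mathbb Q$ we have $b=2$ and $l_0=0$. The bound in Thm. 4.3 is attained, by the infinite fern and local-global compatibility ([GM], [Böc], [Eme2]).
- For $PGL_2$ over an imaginary quadratic field we have $b=4$ and $l_0=1$. Thm. 4.3 gives the conjectured value $3$. The exponent $e=2$ for cusp forms equals the dimension of the families which come from $\mathbb Q$ by base change.
- For $SL_3$ over $\mathbb Q$ the two bounds are $4$ and $3$.
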